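\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmroman}{Theorem}
\renewcommand{\thethmroman}{\Alph{thmroman}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Wf}{W_{\mathrm f}}
\newcommand{\fW}{{}^{\mathrm f}W}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\des}{des}

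\begin{document}

\title{Counterexamples to Lusztig's character formula in small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple algebraic group over a field of characteristic $p$ larger than the Coxeter number. Lusztig's formula predicts the characters of the restricted simple $G$-modules. It holds for $p \gg 0$, and Williamson showed that it can fail in large rank. We show that it fails for $\SL_8$ in characteristic $11$. We also show that Lusztig's conjecture in its original form is false for $\SL_n$ for every $n \geq 9$, beginning with $\SL_9$ in characteristic $17$, and in types $B_r$, $C_r$ and $D_r$ for every $r \geq 11$. In each case the offending module has highest weight $(p-2)\rho$. The proof uses a tilting character formula to convert the character of this module into a calculation at the base point of the affine Grassmannian. We carry out the calculation by localization. The bad primes appear as divisors of numbers of standard Young tableaux, and of one $4 \times 4$ determinant.
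\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Lusztig's character formula}

Let $G$ be a simple, simply connected algebraic group over an algebraically closed field $\Bbbk$ of characteristic $p$, with Coxeter number $h<p$. The central problem in the representation theory of $G$ is to find the characters of the simple modules $L(\lambda)$. By Steinberg's tensor product theorem it is enough to do this for restricted $\lambda$.

In 1979 Lusztig proposed an answer in terms of Kazhdan--Lusztig polynomials of the affine Weyl group \cite{Lus}. We recall it in \eqref{eq:LCF} below, and refer to it as \emph{Lusztig's formula}. There are two standard versions of the conjecture.
\begin{itemize}
\item The \emph{original form} asserts the formula for $\lambda$ in the Jantzen region, that is, for $\langle \lambda+\rho,\alpha_0^\vee\rangle \leq p(p-h+2)$. Here $\alpha_0^\vee$ is the highest coroot.
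\item \emph{Kato's form} \cite{Kat} asserts it for all restricted $\lambda$.
\end{itemize}
When $p \geq 2h-3$ every restricted weight lies in the Jantzen region.

For each root system the formula holds when $p$ is sufficiently large \cite{AJS}, and an explicit but enormous bound is known \cite{Fie12}. It holds for $\SL_n$ with $n \leq 4$ (see \cite[II.8.22]{Jan}). On the other hand Williamson proved that the largest exceptional prime for $\SL_n$ grows at least exponentially with $n$ \cite{Wil17}. This left open the question of which individual groups satisfy the conjecture. As far as we know, the smallest counterexamples found so far have rank about twenty.

\subsection*{Main results}

In this paper we answer this question for $\SL_n$ whenever $n \geq 9$, and also for $n=8$ in the case of Kato's form. The weight involved is always $(p-2)\rho$, which lies in the highest restricted alcove.

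\begin{thmroman} \label{thm:A}
Let $(n,p)$ be one of
\[
(8,11), \qquad (9,17), \qquad (11,83).
\]
Then the character of the simple $\SL_n$-module $L((p-2)\rho)$ in characteristic $p$ is not given by Lusztig's formula.
\end{thmroman}

The first case contradicts Kato's form of the conjecture, and the other two contradict both forms. The last two cases come from a general criterion which can be checked by hand.

Recall that $i$ is a \emph{descent} of a standard Young tableau if $i+1$ lies in a lower row than $i$. Let $\nu$ be a partition with $\nu_1>\nu_2$, and let $d \geq 1$. We write $N_d(\nu)$ for the number of standard tableaux of shape $\nu$ for which one of the following holds:
\begin{itemize}
\item the largest entry is in the first row, and there are $d-1$ descents;
\item the largest entry is not in the first row, and there are $d$ descents.
\end{itemize}

\begin{thmroman} \label{thm:B}
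Let $n \geq 3$, let $\nu$ be a partition of $n-1$ with $\nu_1>\nu_2$, and suppose that $N_d(\nu) \neq 0$. If $p \geq n+2$ is a prime dividing $N_d(\nu)$, then Lusztig's formula is false for the $\SL_n$-module $L((p-2)\rho)$ in characteristic $p$.
\end{thmroman}

For example $N_3(4,3,1)=34$ and $N_3(5,3,2)=83$. More generally we will see that $N_3(a,3,1)=a(9a-19)/2$. This family produces enough primes to treat every larger rank.

\begin{thmroman} \label{thm:C}
Suppose $G=\SL_n$ with $n \geq 9$, or $G$ has type $B_r$, $C_r$ or $D_r$ with $r \geq 11$. Then there is a prime $p \geq 2h-3$ for which Lusztig's formula is false for $L((p-2)\rho)$. In particular, Lusztig's conjecture in its original form is false for each of these groups.
\end{thmroman}

We do not determine the smallest counterexample. Our results say nothing about $\SL_5$, $\SL_6$ and $\SL_7$, about the original form for $\SL_8$, or about the exceptional groups.

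\subsection*{Torsion and earlier counterexamples}

The link between Lusztig's formula and torsion in Schubert varieties is due to Soergel for finite flag varieties \cite{Soe}, and to Fiebig for affine ones \cite{Fie11}. Juteau--Mautner--Williamson showed that such torsion is detected by intersection forms \cite{JMW}.

The idea of choosing a resolution with a smooth fibre, so that the intersection form becomes a problem in Schubert calculus, is Williamson's \cite{Wil17} (see also \cite{HW}). His varieties lie in a finite flag variety, and each factor of the relevant Euler class costs one extra simple root. We work in the affine Grassmannian instead. There a single smooth Schubert variety, one of those classified in \cite{BM}, supplies up to $(n-1)^2/4$ factors at no cost in rank. This is why our examples are so much smaller.

Small counterexamples to two related conjectures have appeared recently. Speyer found the minimal counterexample to James's conjecture \cite{Spe}. Speyer--Williamson have announced counterexamples to Andersen's conjecture on tilting characters (see \cite{EH}), including one for $\SL_4$, where Lusztig's formula is true.

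\subsection*{Reflection subgroups}

One step of our proof resembles Hazi's work on matrix recursion \cite{Haz}. He showed that if one inverts the roots outside a suitable reflection subgroup, then the Hecke category breaks up into copies of the Hecke category of that subgroup. For the $p$-dilated affine Weyl group this means that small objects reappear magnified by a factor of $p$. Hazi used this to bound large $p$-canonical basis elements from below.

We use a similar magnification to study simple modules. It turns a calculation near the base point of the affine Grassmannian into a statement about weights near $p\rho$. For this we need an equality rather than a bound. We quote the geometric principle developed in \cite{Wil19} and \cite{RW22}, where localization is replaced by passing to fixed points of $p$th roots of unity (Theorem~\ref{thm:RW}). The classical analogues of this localization appear later: for the trivial subgroup in \S\ref{sec:loc}, where we evaluate the intersection forms, and for parabolic subgroups in \S\ref{sec:levi}, where we pass to larger groups.

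\section{Affine Weyl groups}

\subsection{Weights and characters}

We follow the notation of \cite{Jan}. Let $X$ be the weight lattice, $\Phi$ the root system, and $\Wf$ the finite Weyl group, with longest element $w_0$. The affine Weyl group $W=\Wf \ltimes \ZZ\Phi$ and the extended group $W_{\mathrm{ext}}=\Wf \ltimes X$ act on $X$ by the \emph{$p$-dilated dot action}
\[
(t_\gamma u) \cdot \kappa = u(\kappa+\rho)-\rho+p\gamma \qquad (u \in \Wf,\ \gamma \in X).
\]
Let $\fW \subset W$ and $\fW_{\mathrm{ext}} \subset W_{\mathrm{ext}}$ consist of those $x$ for which $x \cdot 0$ is dominant. These sets do not depend on $p>h$.

We write $\Delta(\kappa)$, $\nabla(\kappa)$ and $T(\kappa)$ for the Weyl, induced and indecomposable tilting modules of highest weight $\kappa$. The Weyl character $\chi(\kappa)$ is defined for all $\kappa \in X$, and satisfies $\chi(u \cdot \kappa)=(-1)^{\ell(u)}\chi(\kappa)$ for $u \in \Wf$. Let $(-,-)$ be the bilinear form on characters for which the $\chi(\kappa)$ with $\kappa$ dominant are orthonormal. By \cite[II.4.13]{Jan}, for finite-dimensional $G$-modules $M$ and $M'$ we have
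\begin{equation} \label{eq:euler}
(\ch M,\ch M')=\sum_{i \geq 0} (-1)^i \dim \Ext^i_G(M,M').
\end{equation}

For $x \in \fW_{\mathrm{ext}}$ with $x \cdot 0$ restricted, \emph{Lusztig's formula} is the assertion
\begin{equation} \label{eq:LCF}
\ch L(x \cdot 0)=\sum_{\substack{z \in \fW_{\mathrm{ext}}\\ z \leq x}} (-1)^{\ell(x)-\ell(z)} P_{w_0z,w_0x}(1)\, \chi(z \cdot 0).
\end{equation}
For the rest of the paper we fix
\[
\lambda=(p-2)\rho=(t_\rho w_0) \cdot 0.
\]
The element $t_\rho w_0$ is independent of $p$, and hence so are the coefficients in \eqref{eq:LCF} for this weight.

\subsection{The affine Grassmannian}

From now until \S\ref{sec:levi} we take $G=\SL_n$, so that $h=n$ and $\langle \rho,\alpha_0^\vee\rangle=n-1$.

Let $V=\CC^n$ with its standard flag $U_1 \subset \dots \subset U_n=V$, and let $\Lambda_0=V[[t]]$. The \emph{affine Grassmannian} $\Gr$ is the space of $\CC[[t]]$-lattices in $V((t))$ of the same volume as $\Lambda_0$. The \emph{Iwahori subgroup} consists of the elements of $\SL_n(\CC[[t]])$ which preserve $U_\bullet$ modulo $t$. Its orbits on $\Gr$ are indexed by $\fW$, with $y$ corresponding to the orbit of $y^{-1}\Lambda_0$. The identity $e$ corresponds to the base point $\Lambda_0$.

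For $w \in \fW$ let $\mathcal E_w$ be the indecomposable parity sheaf with coefficients in $\Bbbk$ attached to the orbit of $w$ \cite{JMW}. Every Iwahori-constructible parity complex is a direct sum of shifts of these, and $\mathcal E_e$ is the skyscraper sheaf at $\Lambda_0$. For a complex $\mathcal F$ we write $\dim_y \mathcal F$ for the total dimension of its stalk cohomology on the orbit of $y$.

\begin{defn}
A lattice $\Lambda$ is \emph{close} if $t\Lambda_0 \subset \Lambda \subset t^{-1}\Lambda_0$. We call $y \in \fW$ \emph{close} if its orbit consists of close lattices.
\end{defn}

If $y=t_\gamma u$ is close then the coordinates of $\gamma$ lie in $\{0,\pm 1\}$. Since $\langle u\rho-\rho,\alpha_0^\vee\rangle \leq 0$, it follows that
\begin{equation} \label{eq:close}
\langle y \cdot 0,\alpha_0^\vee\rangle \leq 2p.
\end{equation}

\section{The dilation principle}

\subsection{Tilting modules from parity sheaves}

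For $w \in \fW$ write $T_w=T(p\rho+w \cdot 0)$. The following theorem says that the $\Wf$-symmetric tilting characters around the weight $p\rho$ form a $p$-dilated copy of the parity sheaves on $\Gr$.

\begin{thm}[Riche--Williamson] \label{thm:RW}
Suppose $p>n$. For all $w \in \fW$ we have
\[
\ch T_w=\sum_{y \in \fW} (\dim_y \mathcal E_w) \sum_{u \in \Wf} \chi\bigl((t_\rho u y) \cdot 0\bigr).
\]
\end{thm}

This combines two published results. The tilting character formula (\cite{RW22}, or \cite[Theorem~7.6]{AMRW}) identifies $\ch T(x \cdot 0)$ with the antispherical $p$-canonical basis element indexed by $x$, evaluated at $v=1$. By \cite[Theorem~1.1]{RW21}, the element indexed by $t_\rho w$ is the image of the class of $\mathcal E_w$ under the embedding of the spherical module in the antispherical module. At $v=1$ this embedding sends the standard basis element indexed by $y$ to $\sum_{u \in \Wf} t_\rho u y$.

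\subsection{The module $L(\lambda)$}

We now show that the character of $L(\lambda)$ singles out $T_e$ among the tilting modules $T_y$ with $y$ close. Let $G_1$ be the first Frobenius kernel and let $\mathbf T$ be the maximal torus of $G$.

\begin{prop} \label{prop:dual}
Suppose $p \geq n+2$, and let $y \in \fW$ be close. Then
\[
(\ch T_y,\ch L(\lambda))=\begin{cases} 1 & \text{if $y=e$,} \\ 0 & \text{otherwise.} \end{cases}
\]
\end{prop}

\begin{proof}
Let $\mathcal C$ be the category of finite-dimensional $G$-modules all of whose weights $\kappa$ satisfy $\langle \kappa-\lambda,\alpha_0^\vee\rangle<4p$. It is closed under subquotients and under contravariant duality. By \eqref{eq:close}, every weight $\kappa$ of $T_y$ satisfies
\[
\langle \kappa-\lambda,\alpha_0^\vee\rangle \leq \langle 2\rho+y \cdot 0,\alpha_0^\vee\rangle \leq 2(n-1)+2p<4p.
\]
So $T_y$ lies in $\mathcal C$. We record two further facts.
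\begin{enumerate}
\item[(a)] If $M$ lies in $\mathcal C$ and $L(\lambda) \otimes p\gamma$ is a $G_1\mathbf T$-composition factor of $M$, then $\langle \gamma,\alpha_0^\vee\rangle \leq 3$. This is because $\lambda+p\gamma$ is a weight of $M$.
\item[(b)] If every weight $\gamma$ of a $G$-module $N$ satisfies $\langle \gamma,\alpha_0^\vee\rangle \leq 3$, then $H^i(G,N)=H^i(G,N^*)=0$ for $i>0$. Indeed, each composition factor $L(\gamma)$ of $N$ or $N^*$ has $\langle \gamma+\rho,\alpha_0^\vee\rangle \leq n+2 \leq p$. Hence $L(\gamma)=\nabla(\gamma)$, which has no higher cohomology.
\end{enumerate}

The weight $\mu=y \cdot 0+\rho$ is dominant, and $T_y$ is a summand of $\St \otimes T(\mu)$, where $\St=L((p-1)\rho)$. So $T_y$ is projective over $G_1$, and the Lyndon--Hochschild--Serre spectral sequence gives
\begin{equation} \label{eq:LHS}
\Ext^i_G(T_y,M) \cong H^i\bigl(G,\Hom_{G_1}(T_y,M)^{(-1)}\bigr)
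\end{equation}
for every $M$. Take $M=L(\lambda)$. If $\gamma$ is a weight of the dual of $\Hom_{G_1}(T_y,L(\lambda))^{(-1)}$, then $L(\lambda) \otimes p\gamma$ is a $G_1\mathbf T$-quotient of $T_y$. By (a) and (b) the groups \eqref{eq:LHS} vanish for $i>0$. Thus \eqref{eq:euler} gives
\[
(\ch T_y,\ch L(\lambda))=\dim \Hom_G(T_y,L(\lambda)).
\]

Next consider $T_e=T(p\rho)$. By Theorem~\ref{thm:RW} its character is $\ch \St \cdot \sum_{u \in \Wf} e^{u\rho}$. It is projective over $G_1\mathbf T$ with highest weight $p\rho=2(p-1)\rho+w_0\lambda$. It therefore has the projective cover $\widehat Q_1(\lambda)$ of $L(\lambda)$ as a $G_1\mathbf T$-summand. The quotient $\ch \widehat Q_1(\lambda)/\ch \St$ is $\Wf$-invariant, has non-negative coefficients, and contains $e^\rho$ \cite[II.11.4--II.11.7]{Jan}. Hence this summand is all of $T_e$.

It follows that $\Hom_{G_1}(T_e,L(\lambda))$ is one-dimensional, so it is a trivial $G$-module. This proves the result for $y=e$. It also follows that for $M$ in $\mathcal C$, the weights of $\Hom_{G_1}(T_e,M)^{(-1)}$ are the $\gamma$ which occur in (a). By (b) and \eqref{eq:LHS} the module $T_e$ is projective in $\mathcal C$. By duality it is also injective in $\mathcal C$.

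Finally suppose there is a non-zero map $T_y \to L(\lambda)$. The surjection $T_e \to L(\lambda)$ lifts to a $G$-map $f \colon T_e \to T_y$. Over $G_1$ the module $T_y$ is projective and $T_e$ is the projective cover of $L(\lambda)$, so $f$ is a split injection of $G_1$-modules. In particular $f$ is injective. Since $T_e$ is injective in $\mathcal C$, the map $f$ splits over $G$. As $T_y$ is indecomposable, we conclude that $y=e$.
\end{proof}

\subsection{A criterion}

\begin{defn}
Let $\pi \colon Y \to \Gr$ be an Iwahori-equivariant map from a smooth projective variety. We call $\pi$ \emph{admissible} if its image consists of close lattices and $\pi_*\underline{\FF}_Y$ is a parity complex for every field $\FF$. In this case we write $\delta(\pi,p)$ for the number of indecomposable summands of $\pi_*\underline{\Bbbk}_Y$ which are shifts of $\mathcal E_e$.
\end{defn}

\begin{prop} \label{prop:criterion}
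Let $\pi$ be admissible. There is an integer $E(\pi)$, independent of $p$, with the following property. If $p \geq n+2$ and Lusztig's formula holds for $L(\lambda)$ in characteristic $p$, then $\delta(\pi,p)=E(\pi)$.
\end{prop}

\begin{proof}
Let $m_w$ be the number of summands of $\pi_*\underline{\Bbbk}_Y$ which are shifts of $\mathcal E_w$, and set $P=\bigoplus_w T_w^{\oplus m_w}$. Only close $w$ occur, so Proposition~\ref{prop:dual} gives
\[
\delta(\pi,p)=m_e=(\ch P,\ch L(\lambda)).
\]
By Theorem~\ref{thm:RW},
\[
\ch P=\sum_{y \in \fW} (\dim_y \pi_*\underline{\Bbbk}_Y) \sum_{u \in \Wf} \chi\bigl((t_\rho u y) \cdot 0\bigr).
\]
The fibres of $\pi$ have cohomology in even degrees only. So $\dim_y \pi_*\underline{\Bbbk}_Y$ is the Euler characteristic of a fibre, and does not depend on $p$.

Each term $\chi((t_\rho u y) \cdot 0)$ equals $\pm\chi(z \cdot 0)$, where the sign and the element $z \in \fW_{\mathrm{ext}} \cap W t_\rho$ do not depend on $p$. Distinct elements $z \in Wt_\rho$ give distinct weights $z \cdot 0$, because $p\rho$ is regular. The right-hand side of \eqref{eq:LCF} for $x=t_\rho w_0$ is also a combination of these $\chi(z \cdot 0)$ with coefficients independent of $p$. We take $E(\pi)$ to be its pairing with $\ch P$.
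\end{proof}

\section{Towers}

\subsection{Construction}

Fix an integer $m$ with $2 \leq m \leq n-1$. Let $\Fl$ be the variety of pairs $I \subset K$ of subspaces of $V$ with $\dim I=m-1$ and $\dim K=m$. For such a pair set
\[
\Lambda_-=K+t\Lambda_0, \qquad \Lambda_+=t^{-1}I+\Lambda_0.
\]
Since $I \subset K$ we have $t\Lambda_+ \subset \Lambda_-$. So every subspace between $\Lambda_-$ and $\Lambda_+$ is a lattice, and it is close. Define
\[
Y(I,K)=\{\Lambda \in \Gr : \Lambda_- \subset \Lambda \subset \Lambda_+\}.
\]
This is the Grassmannian of $(n-m)$-dimensional subspaces of $\Lambda_+/\Lambda_-$. It contains $\Lambda_0$, and its tangent space there is
\begin{equation} \label{eq:tangent}
\Hom(\Lambda_0/\Lambda_-,\Lambda_+/\Lambda_0) \cong \Hom(V/K,I).
\end{equation}

\begin{constr} \label{constr:tower}
Let $\sigma=(\sigma_1,\dots,\sigma_m)$ be a partition with $\sigma_1 \leq n-m$, and let $j \in \{0,1\}$. Put $a_i=n-m+i-\sigma_i$, so that $1 \leq a_1<\dots<a_m \leq n$.

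Let $Z=Z(\sigma,j)$ be the variety of all
\[
0=F_0 \subset F_1 \subset \dots \subset F_m=K \quad \text{and} \quad F_j \subset I \subset K,
\]
where $\dim F_i=i$, $F_i \subset U_{a_i}$ for $i \geq 1$, and $\dim I=m-1$. Let $Y$ be the Grassmann bundle over $Z$ with fibres $Y(I,K)$. We write
\[
\pi=\pi(\sigma,j) \colon Y \longrightarrow \Gr
\]
for the map which remembers only the lattice.
\end{constr}

The variety $Z$ is an iterated projective bundle. Its successive fibres have dimensions $a_i-i$ for $1 \leq i \leq m$, and then $m-1-j$. Writing $R=(m-1)(n-m)$ for the dimension of \eqref{eq:tangent}, we find that
\begin{equation} \label{eq:dim}
\dim Z-R=n-1-|\sigma|-j.
\end{equation}
The ring $H^*(Z;\ZZ)$ is free as an abelian group, and is generated by the classes
\[
x_i=c_1\bigl((F_i/F_{i-1})^*\bigr) \quad (1 \leq i \leq m), \qquad z=c_1\bigl((K/I)^*\bigr).
\]
When all the successive fibres have positive dimension, these classes are a basis of $H^2(Z;\ZZ)$.

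\begin{lem} \label{lem:admissible}
The map $\pi(\sigma,j)$ is admissible.
\end{lem}

\begin{proof}
Equivariance and closeness are clear. For parity it is enough to show that $Y$ is a generalized Bott--Samelson variety, by \cite[\S 4.1]{JMW}.

For $1 \leq i \leq m$ let $P_i \subset \SL_n(\CC)$ be the standard parabolic subgroup whose only non-trivial Levi block is on the coordinates $i,\dots,a_i$. Let $P_{m+1}$ be the standard parabolic subgroup with blocks on $j+1,\dots,m$ and on $m+1,\dots,n$. Write $\mathcal P_i$ for the preimage of $P_i$ in $\mathcal P_0=\SL_n(\CC[[t]])$. Let $\mathcal P$ be the parahoric subgroup which stabilizes the two lattices $\Lambda_\pm$ attached to $(U_{m-1},U_m)$. Then $Y(U_{m-1},U_m)=\mathcal P/(\mathcal P \cap \mathcal P_0)$, and
\[
Y \cong \mathcal P_1 \times^{\mathcal P_1 \cap \mathcal P_2} \mathcal P_2 \times \dots \times^{\mathcal P_m \cap \mathcal P_{m+1}} \mathcal P_{m+1} \times^{\mathcal P_{m+1} \cap \mathcal P} \mathcal P/(\mathcal P \cap \mathcal P_0).
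\]
The isomorphism sends $(g_1,\dots,g_{m+1},g)$ to the point with
\[
F_i=g_1 \dotsm g_i U_i, \qquad I=g_1 \dotsm g_{m+1}U_{m-1}, \qquad \Lambda=g_1 \dotsm g_{m+1}g\Lambda_0.
\]
Under this isomorphism $\pi$ is the multiplication map.
\end{proof}

\subsection{The intersection form}

Let $\mathbf e$ be the Euler class of the rank $R$ bundle $\Hom(I,V/K)$, either on $\Fl$ or on $Z$. Define an integral bilinear form on $H^*(Z;\ZZ)$ by
\[
B(\alpha,\beta)=\int_Z \alpha\beta\,\mathbf e.
\]

\begin{lem} \label{lem:rank}
The number $\delta(\pi,p)$ is the rank of $B$ modulo $p$.
\end{lem}

\begin{proof}
By \cite[Proposition~3.2]{JMW}, the multiplicities of the shifts of $\mathcal E_e$ in $\pi_*\underline{\Bbbk}_Y$ are the ranks over $\Bbbk$ of the intersection forms on the homology of $\pi^{-1}(\Lambda_0) \subset Y$. This fibre is the section of $Y \to Z$ given by $\Lambda_0$, so it is a smooth subvariety isomorphic to $Z$. By \eqref{eq:tangent} its normal bundle is dual to $\Hom(I,V/K)$. The self-intersection formula and Poincar\'e duality on $Z$ now identify the sum of these forms with $\pm B$.
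\end{proof}

\begin{cor} \label{cor:det}
Suppose $\dim Z-R=2s$ for some integer $s \geq 0$. Let $D$ be the determinant of $B$ on $H^{2s}(Z;\ZZ)$. If $D \neq 0$ and $p \geq n+2$ divides $D$, then Lusztig's formula is false for $L(\lambda)$ in characteristic $p$.
\end{cor}

\begin{proof}
For degree reasons $B$ is the orthogonal sum of its restriction to $H^{2s}(Z;\ZZ)$ and its restriction to the other degrees. So the rank of $B$ modulo $p$ is less than its rank over $\mathbb Q$.

For all sufficiently large primes $p'$, the rank of $B$ modulo $p'$ equals its rank over $\mathbb Q$, and Lusztig's formula holds in characteristic $p'$ \cite{AJS}. By Lemma~\ref{lem:admissible}, Lemma~\ref{lem:rank} and Proposition~\ref{prop:criterion}, the integer $E(\pi)$ is therefore the rank of $B$ over $\mathbb Q$. Hence $\delta(\pi,p)<E(\pi)$, and the result follows from Proposition~\ref{prop:criterion}.
\end{proof}

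\section{Localization} \label{sec:loc}

\subsection{A fixed point formula}

Let $f$ be a polynomial in $z$ whose coefficients are symmetric functions. We write $f(A;z)$ for the result of evaluating the coefficients on a finite multiset $A$, and $1^k$ for the multiset consisting of $k$ ones. We regard $f$ as a cohomology class on $\Fl$ by taking $A$ to be the Chern roots of $K^*$.

\begin{lem} \label{lem:fixed}
If $f$ is homogeneous of degree $n-1$, then
\[
\int_{\Fl} f\,\mathbf e=\sum_{k=1}^m (-1)^{m-k}\binom{n}{m-k} f(1^k;1).
\]
\end{lem}

\begin{proof}
We localize with respect to the diagonal torus, with equivariant parameters $u_1,\dots,u_n$. The fixed points of $\Fl$ are indexed by pairs $i \in J \subset \{1,\dots,n\}$ with $|J|=m$. Here $J$ gives the coordinates of $K$, and $i$ is the coordinate missing from $I$. Write $u_J$ for the multiset of $u_a$ with $a \in J$.

The tangent bundle of $\Fl$ has a filtration with subquotients
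\[
\Hom(I,K/I), \qquad \Hom(K/I,V/K), \qquad \Hom(I,V/K).
\]
The Euler class of the third one cancels with $\mathbf e$. At the fixed point $(i,J)$ the first two have Euler classes $\prod_{a \in J \setminus \{i\}}(u_a-u_i)$ and $\prod_{b \notin J}(u_i-u_b)$. Therefore
\begin{equation} \label{eq:AB}
\int_{\Fl} f\,\mathbf e=(-1)^{m-1}\sum_{i=1}^n \frac{\sum_{J \ni i} f(u_J;u_i)}{\prod_{l \neq i}(u_i-u_l)}.
\end{equation}

Let $\xi_1,\dots,\xi_n$ be commuting variables, and identify monomials in them with multisets of the $u_l$. Compare the terms of degree $m$ on the two sides of
\[
\xi_i\prod_{l \neq i}(1+\xi_l)=\Bigl(\sum_{k \geq 1}(-1)^{k-1}\xi_i^k\Bigr)\prod_{l=1}^n(1+\xi_l).
\]
This shows that the numerator in \eqref{eq:AB} is the value at $z=u_i$ of
\[
g(z,u)=\sum_{k=1}^m(-1)^{k-1}\sum_{\substack{S \subset \{1,\dots,n\}\\ |S|=m-k}} f\bigl(u_S \sqcup \{\underbrace{z,\dots,z}_{k}\};z\bigr).
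\]
The polynomial $g$ does not depend on $i$, and it is homogeneous of degree $n-1$ in $z,u_1,\dots,u_n$.

The sum $\sum_i u_i^c/\prod_{l \neq i}(u_i-u_l)$ is $0$ for $0 \leq c<n-1$ and is $1$ for $c=n-1$. So \eqref{eq:AB} equals $(-1)^{m-1}$ times the coefficient of $z^{n-1}$ in $g$. This coefficient is $g(1,0)$, which gives the result.
\end{proof}

\begin{rem}
The class $\mathbf e$ is the class of the Hessenberg variety $\{(I,K) : \theta I \subset K\}$, for $\theta$ a generic endomorphism of $V$ (see \cite{AT}). This variety is the closure of a generic torus orbit. When $f$ does not involve $z$, Lemma~\ref{lem:fixed} is Klyachko's formula \cite{Kly}. The Schubert coefficients of generic torus orbits are studied in \cite{NT}. We do not need these facts.
\end{rem}

For $\beta \in \ZZ_{\geq 0}^m$ let $s_\beta=\det(h_{\beta_a-a+b})_{1 \leq a,b \leq m}$, where $h_c$ is the complete symmetric function of degree $c$. This is a Schur function if $\beta$ is a partition. In general it is zero or a Schur function up to sign. Set
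\begin{equation} \label{eq:phi}
\varphi(\beta)=\sum_{k=1}^m(-1)^{m-k}\binom{n}{m-k}s_\beta(1^k),
\end{equation}
and let $\varepsilon_1,\dots,\varepsilon_m$ be the standard basis of $\ZZ^m$.

\begin{prop} \label{prop:integral}
Let $Z=Z(\sigma,j)$, and suppose that $|\beta|+c=\dim Z-R$. Then
\[
\int_Z x^\beta z^c\,\mathbf e=\begin{cases}
\varphi(\sigma+\beta) & \text{if $j=0$,} \\
\varphi(\sigma+\beta+\varepsilon_1)-\varphi(\sigma+\beta) & \text{if $j=1$.}
\end{cases}
\]
\end{prop}

\begin{proof}
We use the argument of Kempf--Laksov \cite{KL}. Let $\widetilde{\Fl} \to \Fl$ be the bundle of complete flags $F_\bullet$ in $K$. Pushforward along this bundle is linear over $H^*(\Fl)$, and sends $\prod_i x_i^{\alpha_i+m-i}$ to $s_\alpha$.

Inside $\widetilde{\Fl}$, the variety $Z(\sigma,0)$ is cut out by the successive vanishing of the maps $F_i/F_{i-1} \to V/U_{a_i}$. Each is a regular section of a bundle of rank $n-a_i=\sigma_i+m-i$. So $Z(\sigma,0)$ has class $\prod_i x_i^{\sigma_i+m-i}$. Inside $Z(\sigma,0)$, the variety $Z(\sigma,1)$ is cut out by the vanishing of $F_1 \to K/I$, which contributes a factor $x_1-z$.

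Hence the pushforward of $x^\beta z^c$ from $Z$ to $\Fl$ is $s_{\sigma+\beta}z^c$ if $j=0$, and is $(s_{\sigma+\beta+\varepsilon_1}-s_{\sigma+\beta}z)z^c$ if $j=1$. By \eqref{eq:dim} this has degree $n-1$. Now apply Lemma~\ref{lem:fixed}.
\end{proof}

\subsection{Tableaux}

For a non-empty partition $\beta$, let $A_d(\beta)$ be the number of standard tableaux of shape $\beta$ with $d$ descents. By \cite[Proposition~7.19.12]{Sta},
\[
\sum_{k \geq 1}s_\beta(1^k)q^{k-1}=\frac{\sum_d A_d(\beta)q^d}{(1-q)^{|\beta|+1}}.
\]
By \eqref{eq:phi}, the number $\varphi(\beta)$ is the coefficient of $q^{m-1}$ in $(1-q)^n$ times this series. Therefore
\begin{equation} \label{eq:des}
\varphi(\beta)=\begin{cases}
A_{m-1}(\beta) & \text{if $|\beta|=n-1$,} \\
A_{m-1}(\beta)-A_{m-2}(\beta) & \text{if $|\beta|=n-2$.}
\end{cases}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $m=d+1$, and let $\sigma$ be the partition obtained from $\nu$ by removing the last box of the first row. Consider the standard tableaux of shape $\nu$ with $n-1$ in the first row. Deleting this entry is a bijection onto the standard tableaux of shape $\sigma$, and it preserves descents. So
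\begin{equation} \label{eq:N}
N_d(\nu)=A_{d-1}(\sigma)+A_d(\nu)-A_d(\sigma).
\end{equation}

A standard tableau with $l$ boxes and $d'$ descents has at most $d'+1$ rows and at most $l-d'$ columns. As $N_d(\nu) \neq 0$, either $A_{d-1}(\sigma)$ or $A_d(\nu)$ is non-zero. In both cases $\sigma$ has at most $m$ rows and $1 \leq \sigma_1 \leq n-m$. So Construction~\ref{constr:tower} applies to $\sigma$ with $j=1$.

Since $|\sigma|=n-2$, equation \eqref{eq:dim} gives $\dim Z=R$. By Proposition~\ref{prop:integral}, \eqref{eq:des} and \eqref{eq:N}, the form $B$ on $H^0(Z;\ZZ)$ is the $1 \times 1$ matrix with entry
\begin{equation} \label{eq:Nphi}
\varphi(\nu)-\varphi(\sigma)=N_d(\nu).
\end{equation}
The theorem follows from Corollary~\ref{cor:det} with $s=0$.
\end{proof}

\section{Counterexamples}

\subsection{Special linear groups}

All the values of $s_\beta(1^k)$ below come from Weyl's dimension formula.

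\begin{exam} \label{exam:family}
Let $\nu=(a,3,1)$ with $a \geq 4$, so that $n=a+5$. Take $d=3$ and $m=4$. If $\beta$ has exactly three rows then $\varphi(\beta)=s_\beta(1^4)-n\,s_\beta(1^3)$. For $b \geq 3$ we have
\[
s_{(b,3,1)}(1^4)=\tfrac52(b-2)(b+1)(b+3), \qquad s_{(b,3,1)}(1^3)=\tfrac32(b-2)(b+1).
\]
Using \eqref{eq:Nphi} with $b=a$ and $b=a-1$, we obtain
\[
N_3(a,3,1)=\tfrac52(3a^2+a-6)-3(a+5)(a-1)=\frac{a(9a-19)}{2}.
\]
In particular, for $n=9$ we get $N_3(4,3,1)=(175-9 \cdot 15)-(60-9 \cdot 6)=34$.
\end{exam}

\begin{exam} \label{exam:83}
Let $\nu=(5,3,2)$, so that $n=11$, and again take $d=3$. We have
\[
\varphi(5,3,2)=300-11 \cdot 15=135, \qquad \varphi(4,3,2)=140-11 \cdot 8=52.
\]
So $N_3(5,3,2)=83$.
\end{exam}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The cases $(9,17)$ and $(11,83)$ follow from Theorem~\ref{thm:B} together with Examples~\ref{exam:family} and~\ref{exam:83}.

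Now let $n=8$. Take $m=3$, $\sigma=(3,2,0)$ and $j=0$. The successive fibres of $Z$ have dimensions $2$, $3$, $5$ and $2$. So $\dim Z=12$, while $R=10$, and $x_1,x_2,x_3,z$ is a basis of $H^2(Z;\ZZ)$. By Proposition~\ref{prop:integral},
\[
B(x_a,x_b)=\varphi(\sigma+\varepsilon_a+\varepsilon_b), \qquad B(x_a,z)=\varphi(\sigma+\varepsilon_a), \qquad B(z,z)=\varphi(\sigma).
\]
For each weight $\beta$ which occurs here we have $s_\beta(1)=0$, so $\varphi(\beta)=s_\beta(1^3)-8s_\beta(1^2)$. The values are as follows, where we write $520$ for $(5,2,0)$ and so on.
\[
\begin{array}{c|cccccc|ccc|c}
\beta & 520 & 430 & 421 & 340 & 331 & 322 & 420 & 330 & 321 & 320 \\ \hline
s_\beta(1^3) & 42 & 24 & 15 & 0 & 6 & 3 & 27 & 10 & 8 & 15 \\
s_\beta(1^2) & 4 & 2 & 0 & 0 & 0 & 0 & 3 & 1 & 0 & 2 \\ \hline
\varphi(\beta) & 10 & 8 & 15 & 0 & 6 & 3 & 3 & 2 & 8 & -1
\end{array}
\]
Thus the determinant of $B$ on $H^2(Z;\ZZ)$ is
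\[
\det\begin{pmatrix}
10 & 8 & 15 & 3 \\
8 & 0 & 6 & 2 \\
15 & 6 & 3 & 8 \\
3 & 2 & 8 & -1
\end{pmatrix}
=-\det\begin{pmatrix}
19 & 14 & 39 \\
14 & 4 & 22 \\
39 & 22 & 67
\end{pmatrix}
=-704=-2^6 \cdot 11.
\]
(The kernel modulo $11$ contains the vector $(1,2,5,3)$.) Since $11 \geq n+2$, Corollary~\ref{cor:det} applies with $s=1$.
\end{proof}

\subsection{Levi subgroups} \label{sec:levi}

We now let $G$ be an arbitrary simple, simply connected group of classical type. The following reduction is well known.

\begin{lem} \label{lem:levi}
Suppose $p>h$, and that the Dynkin diagram of $G$ contains a subdiagram $J$ of type $A_{n-1}$. If Lusztig's formula is false for the $\SL_n$-module $L((p-2)\rho)$, then it is false for the $G$-module $L((p-2)\rho)$.
\end{lem}

\begin{proof}
The right-hand side of \eqref{eq:LCF} is the character of the simple module $L_q(x \cdot 0)$ for Lusztig's quantum group at a complex primitive $p$th root of unity (see \cite{ABG}). So Lusztig's formula for $\lambda$ says that $\ch L(\lambda)=\ch L_q(\lambda)$.

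In either module, consider the sum of the weight spaces for weights in $\lambda-\ZZ_{\geq 0}J$. This is the simple module of highest weight $\lambda$ for the Levi subgroup, or Levi subalgebra, attached to $J$. For $L(\lambda)$ this is Smith's theorem \cite[II.2.11]{Jan}. The same proof works for $L_q(\lambda)$: this sum is killed by the raising operators for the simple roots outside $J$, so a proper non-zero Levi submodule of it would generate a proper non-zero submodule of $L_q(\lambda)$.

The derived group of the Levi subgroup is $\SL_n$, and $\lambda$ restricts to the weight $(p-2)\rho$ of $\SL_n$. So equality of the two characters for $G$ implies equality for $\SL_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
For $\SL_9$ and $\SL_{10}$ we take $p=17$, using Theorem~\ref{thm:A} and Lemma~\ref{lem:levi}.

In every other case $G$ is $\SL_r$, or has type $B_r$, $C_r$ or $D_r$, for some $r \geq 11$. Then $h \leq 2r$, and the Dynkin diagram contains a subdiagram of type $A_{n-1}$ for each $n \leq r$. By Lemma~\ref{lem:levi} it is enough to find $n \leq r$ and a prime $p \geq 4r-3$ such that Lusztig's formula is false for the $\SL_n$-module $L((p-2)\rho)$.

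For $11 \leq r \leq 21$ we take $(n,p)=(11,83)$. For $r \geq 22$, Lemma~\ref{lem:primes} provides a prime $p \equiv 8 \pmod 9$ with $4r-3 \leq p \leq 9r-64$. Write $p=9a-19$ and $n=a+5$. Then $a \geq 4$, $n \leq r$ and $p \geq n+2$. By Example~\ref{exam:family} the prime $p$ divides the non-zero integer $N_3(a,3,1)$, so Theorem~\ref{thm:B} applies.

Finally, when $p \geq 2h-3$ we have
\[
\langle \lambda+\rho,\alpha_0^\vee\rangle=(p-1)(h-1) \leq p(p-h+2).
\]
So $\lambda$ lies in the Jantzen region.
\end{proof}

\appendix

\section{Primes congruent to $8$ modulo $9$}

\begin{lem} \label{lem:primes}
For every integer $r \geq 22$ there is a prime $p \equiv 8 \pmod 9$ with $4r-3 \leq p \leq 9r-64$.
\end{lem}

\begin{proof}
The primes $107$, $179$, $197$ and $359$ work for $r$ in the ranges
\[
[19,27], \qquad [27,45], \qquad [29,50], \qquad [47,90]
\]
respectively. For $r \geq 56$ we have $8r-8 \leq 9r-64$. Taking $x=4r-4$, it is then enough to show that the interval $(x,2x]$ contains a prime congruent to $8$ modulo $9$ for every $x \geq 220$.

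For $x<5381$, one of the primes $359$, $701$, $1367$, $2699$ and $5381$ lies in this interval. For larger $x$ let $\Pi(x)$ be the number of primes $p \leq x$ with $p \equiv 8 \pmod 9$. By \cite[Corollary~1.6]{BMOR}, for $x \geq 50 \cdot 9^2=4050$ we have
\[
\frac{x}{6\log x}<\Pi(x)<\frac{x}{6\log x}\left(1+\frac{5}{2\log x}\right).
\]
In this range $2\log x/\log 2x>1.8$ and $1+5/(2\log x)<1.4$. So $\Pi(2x)>\Pi(x)$.
\end{proof}

\end{document}
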